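\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\DD}{\mathcal D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title{The mapping torus of an injective endomorphism of a hyperbolic group is hyperbolic relative to the malnormal hull of its Baumslag--Solitar subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\phi$ be any injective endomorphism of any word hyperbolic group. We prove that its mapping torus is strongly hyperbolic relative to a canonical finite family of smaller mapping tori, and that no finer family has this property. In particular, the mapping torus is hyperbolic exactly when it contains no $\BS(1,d)$ with $d\ge1$. It has Rapid Decay exactly when it contains no $\BS(1,d)$ with $d\ge2$.
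\end{abstract}

\section{Introduction}

Let $G$ be a word hyperbolic group, possibly with torsion, and let $\phi:G\to G$ be an injective endomorphism, with mapping torus
$$M_\phi=\langle G,t\mid tgt^{-1}=\phi(g)\text{ for all }g\in G\rangle .$$
For an automorphism of a free group, the geometry of $M_\phi$ is governed by the conjugacy classes of polynomial growth \cite{GL}. For endomorphisms, growth is no longer the right invariant. Under $a\mapsto a^2$, $b\mapsto b^2$ every non-trivial conjugacy class of $F(a,b)$ grows exponentially. Yet $M_\phi$ is generated by two copies of $\BS(1,2)$ that share $t$, so it is not hyperbolic relative to any proper subgroups.

We use an algebraic invariant instead. A \emph{BS-subgroup} is a subgroup isomorphic to $\BS(1,d)=\langle a,s\mid sas^{-1}=a^d\rangle$ for some $d\ge1$; this includes $\Z^2$. A \emph{malnormal system} is a conjugation invariant set of infinite self-normalizing subgroups, any two of which have finite intersection. It \emph{carries} the subgroups of its members. The \emph{malnormal hull} of the BS-subgroups is a malnormal system which carries all BS-subgroups, and whose members are carried by every other such system. These conditions determine it uniquely.

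\begin{theorem}\label{main}
Let $\phi$ be an injective endomorphism of a hyperbolic group $G$. The malnormal hull of the BS-subgroups of $M_\phi$ exists and consists of finitely many conjugacy classes. They have representatives $P_i=\langle H_i,s_i\rangle$, $1\le i\le r$, where $H_i\le G$ is finitely generated, $s_i\in Gt^{p_i}$ with $p_i\ge1$, and $s_iH_is_i^{-1}\le H_i$. Moreover:
\begin{enumerate}
\item[(1)] $M_\phi$ is weakly hyperbolic relative to $(H_1,\dots,H_r)$.
\item[(2)] $M_\phi$ is strongly hyperbolic relative to $(P_1,\dots,P_r)$. Each $P_i$ is parabolic in every strong relatively hyperbolic structure on $M_\phi$, and no $P_i$ is strongly hyperbolic relative to proper subgroups.
\item[(3)] If $M_\phi$ contains no $\BS(1,d)$ with $d\ge2$, for instance if $\phi$ is an automorphism, then each $s_i$ induces an automorphism of $H_i$ of polynomial growth.
\end{enumerate}
\end{theorem}

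The two notions of relative hyperbolicity are recalled in \S\ref{s:rh}. The $P_i$ are canonical up to conjugacy, while the $H_i$ involve a choice. The case $r=0$ gives a hyperbolization theorem, and part (3) leads to a criterion for Rapid Decay.

\begin{corollary}\label{hyp}
$M_\phi$ is hyperbolic if and only if it contains no $\BS(1,d)$ with $d\ge1$.
\end{corollary}

\begin{corollary}\label{RD}
$M_\phi$ has Rapid Decay if and only if it contains no $\BS(1,d)$ with $d\ge2$.
\end{corollary}

Earlier work follows two lines. The first concerns automorphisms. For free groups, Corollary \ref{hyp} is due to Bestvina--Feighn \cite{BF} and Brinkmann \cite{Br}, and relative hyperbolicity to Gautero--Lustig \cite{GL}, Ghosh \cite{Gh} and Dahmani--Li \cite{DL}. Dahmani--Krishna \cite{DK} extended the latter to automorphisms of torsion-free hyperbolic groups. In that case our peripheral family is theirs (Remark \ref{compare}).

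The second line concerns endomorphisms of free groups. Here Corollary \ref{hyp} is due to Kapovich \cite{Ka} for immersions and to Mutanguha \cite{Mu} in general; \cite{Mu} proposes an extension to torsion-free hyperbolic groups. In later work, which we know through the accounts in \cite{KM,Kr,Li}, Mutanguha obtains relative hyperbolicity with free-by-cyclic peripheral subgroups. That conclusion excludes $\BS(1,d)$ for $d\ge2$. Swathi Krishna \cite{Kr} treats endomorphisms of free products under a strict type-preservation hypothesis, and proves Corollary \ref{RD} for free groups. Linton \cite{Li} shows that finitely generated mapping tori of free groups of arbitrary rank are hyperbolic relative to mapping tori of free groups of finite rank.

Theorem \ref{main} allows torsion, non-surjective maps and all BS-subgroups. It also allows $\phi(G)$ to be distorted in $G$, as can happen for $G=A*F$ when $A$ contains a distorted copy of the free group $F$. For this reason we prove a combination theorem, Theorem \ref{comb}, whose hypotheses concern only the coned-off graph.

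The other main ingredient does not use hyperbolicity of $G$. The words ``built from'' refer to a finite hierarchy of relatively hyperbolic structures and splittings, see Definition \ref{built}.

\begin{proposition}\label{access}
Let $G$ be the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finitely generated and have at most one end. Let $\phi:G\to G$ be injective. Then $M_\phi$ is built from the mapping torus subgroups over conjugates of the one-ended vertex groups.
\end{proposition}

Its proof occupies most of \S\S\ref{s:models}--\ref{s:proof}. The key step is to enlarge $G$, without changing $M_\phi$, until $\phi$ maps vertex groups \emph{onto} vertex groups. Finite generation may be lost, but one gains a dichotomy: in the irreducible case, either $\phi$ is an automorphism or it is represented by an injective map of a tree.

\section{Relative hyperbolicity}\label{s:rh}

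An action on a set or graph is \emph{cofinite} if the quotient is finite. A graph is \emph{fine} if each edge lies in only finitely many circuits (embedded loops) of any given length. A \emph{Bowditch graph} for a group $Q$ is a connected fine hyperbolic graph with a cofinite $Q$-action that has finite edge stabilizers. Then $Q$ is \emph{(strongly) hyperbolic relative to} the infinite vertex stabilizers, taken up to conjugacy. These are called \emph{peripheral}, and their subgroups \emph{parabolic}. We do not require finite generation; see \cite{Bo2,Hr} for the equivalence with other definitions. A group with finite generating set $S$ is \emph{weakly hyperbolic} relative to $(H_i)$ if its Cayley graph for $S\cup\bigcup H_i$ is hyperbolic.

We use the following facts.
\begin{enumerate}
\item[(H1)] A Bowditch graph stays fine when finitely many orbits of edges are added. The coned-off Cayley graph for a finite relative generating set is again a Bowditch graph. It maps to the given one by an equivariant quasi-isometry that matches the vertices with infinite stabilizer \cite{Bo2,MPW}.
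\item[(H2)] Collapsing disjoint, uniformly quasi-convex sets of vertices of a hyperbolic graph to points gives a hyperbolic graph \cite{Bo2,KR}.
\item[(H3)] Let $Q$ be finitely generated and relatively hyperbolic. The peripheral subgroups are finitely generated and form a malnormal system. A subgroup containing no $F_2$ is finite, two-ended or parabolic. A non-parabolic two-ended subgroup lies in a maximal one, which may be added to the peripheral family. Two-ended peripheral subgroups may be deleted. A peripheral subgroup that is itself relatively hyperbolic may be replaced by its own peripheral subgroups \cite{Bo2,DS1,Os1,Os2}.
\item[(H4)] Let $Q$ be hyperbolic relative to $(P_i)$, with finite generating set $S$. If each $P_i$ has a hyperbolic Cayley graph for a generating set $Y_i$, then the Cayley graph of $Q$ for $S\cup\bigcup Y_i$ is hyperbolic \cite[Theorem 1.12 and \S4]{AHO}.
\end{enumerate}

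Let $M$ be the mapping torus of an endomorphism $\phi$ of any group $G$. Define $\chi:M\to\Z$ by $\chi(t)=1$ and $\chi(G)=0$. Its kernel $N$ is the direct limit of $G$ under $\phi$. We write $\pi:G\to N$ for the natural map, and omit $\pi$ if $\phi$ is injective. A \emph{mapping torus subgroup over} $H\le N$ is a subgroup $\langle H,s\rangle$ with $\chi(s)>0$ and $sHs^{-1}\le H$. It is the mapping torus of an injective endomorphism of $H$, and it meets $N$ in $\bigcup_k s^{-k}Hs^k$.

A self-map $f$ of a $G$-set $V$ is \emph{$\phi$-equivariant} if $f(gv)=\phi(g)f(v)$. Then $M$ acts on the direct limit $V_\infty$ of $V$ under $f$, with $t\,v_\infty=(fv)_\infty$. We call $v$ \emph{periodic} if $gf^p(v)=v$ for some $g\in G$ and $p\ge1$.

\begin{lemma}\label{limit}
If $V$ is cofinite, then every $M$-orbit in $V_\infty$ contains a point $v_\infty$ with $v$ periodic. If $gf^p(v)=v$ with $p$ minimal, then the stabilizer of $v_\infty$ is the mapping torus subgroup $\langle\pi(G_v),s\rangle$, where $s=\pi(g)t^p$.
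\end{lemma}

\begin{proof}
The first claim holds because $V/G$ is finite. An element fixing $v_\infty$ has $\chi$-value in $p\Z$. After multiplying and conjugating by powers of $s$, it is $\pi(h)$ for some $h\in G$. Then $(gf^p)^k(hv)=v$ for large $k$, so $s^k\pi(h)s^{-k}\in\pi(G_v)$.
\end{proof}

The next theorem is a variant of those of Gautero \cite{Ga} and Mj--Reeves \cite{MR}.

\begin{theorem}\label{comb}
Let $\phi$ be injective, let $\Gamma$ be a Bowditch graph for $G$, and let $W$ be its set of vertices with infinite stabilizer. Let $f$ be a $\phi$-equivariant quasi-isometric embedding of the vertex set of $\Gamma$ into itself. Assume:
\begin{enumerate}
\item[(a)] For every $\Lambda$ there are $n,D$ such that, for all vertices $u,v$,
$$\Lambda\, d(f^nu,f^nv)\le\max\{d(u,v),\,d(f^{2n}u,f^{2n}v)\}+D.$$
\item[(b)] There is $k\ge1$ such that, for every $\rho$, the $\rho$-neighborhoods of $f^k\Gamma$ and $gf^k\Gamma$ meet in a set of diameter bounded independently of $g\in G\smallsetminus\phi(G)$.
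\item[(c)] For every $R$ there is $n$ with $\max_{0\le i\le n}d(f^iu,f^iv)>R$ for all distinct $u,v\in W$.
\end{enumerate}
Then $M$ is hyperbolic relative to the stabilizers of the points of $W_\infty$.
\end{theorem}

\begin{proof}
By (c), $f$ is injective on $W$. The hypotheses are invariant under equivariant quasi-isometry. So by (H1) we may assume that $\Gamma$ is a coned-off Cayley graph, with vertex set $G\sqcup W$, and that $f=\phi$ on $G$.

Let $B$ be the Bass--Serre tree of $M$. Each vertex $b=hG$ has a \emph{successor} $ht^{-1}G$. A geodesic in $B$ first ascends and then descends, so it has at most one interior \emph{apex}. The graph $M\times_G\Gamma$ has one component $\Gamma_b$ over each vertex $b$. Put $F[h,x]=[ht^{-1},fx]$, and form an $M$-graph $X$ by adding a \emph{vertical} edge from each vertex to its $F$-image.

\smallskip\noindent
\emph{$X$ is hyperbolic.} A $\kappa$-section over a geodesic $(b_i)$ of $B$ is a sequence $x_i\in\Gamma_{b_i}$ with $d(Fx_i,x_j)\le\kappa$ whenever $b_j$ is the successor of $b_i$. For two such sections let $\ell_i$ be their distance in $\Gamma_{b_i}$. We use the Bestvina--Feighn theorem (\cite{BF}; see \cite{KS} for non-proper spaces). It says that $X$ is hyperbolic if there is $n'$ such that $\max\{\ell_{-n'},\ell_{n'}\}\ge2\ell_0$ whenever $\ell_0$ exceeds a bound depending on $\kappa$.

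Let $L$ be the multiplicative constant of $f$. Take $n$ from (a) for $\Lambda=3L^k$, and put $n'=n+k$. Suppose there is an apex $b_j$ with $|j|\le n$, and translate it to the vertex $G$. Then $b_{j-k}=gt^kG$ and $b_{j+k}=g't^kG$ with $g,g'\in G$ and $g^{-1}g'\notin\phi(G)$. So (b) bounds $\ell_j$, and hence $\ell_0$, in terms of $\kappa$. If there is no such apex, then (a) applies to $\ell_{-n},\ell_0,\ell_n$. The last $k$ steps lose at most a factor $L^k$, so $3\ell_0\le\max\{\ell_{-n'},\ell_{n'}\}+D(\kappa)$, as required.

\smallskip
For $\omega\in W_\infty$, the vertices $[h,w]$ with $hw_\infty=\omega$ span a connected vertical subgraph $Z_\omega$. It meets each $\Gamma_b$ at most once, because $f$ is injective on $W$. It therefore projects isomorphically to a subtree of $B$, and is isometrically embedded in $X$. Collapsing each $Z_\omega$ to a vertex gives a graph $\widehat X$, which is hyperbolic by (H2). Its vertex set is $M\sqcup W_\infty$. Every edge has an endpoint in $M$, and these vertices have finite valence. It remains to prove fineness.

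\smallskip\noindent
\emph{$\widehat X$ is fine.} A circuit of length $\le r$ through a given vertex $h\in M$ lifts to a circuit $\gamma$ in $X$, made of at most $r$ edges and of geodesics in distinct trees $Z_\omega$. We first bound the lengths of these geodesics in terms of $r$. If one is very long, then by thinness of polygons it stays close to another one for a long time. Their projections to $B$ then share a long monotone segment, over which the two trees are at bounded $X$-distance. They are also at bounded distance in the fibres: push a connecting path forward into a single fibre, and use that $f$ is a quasi-isometric embedding. This contradicts (c). So $\gamma$ has length at most some $r'=r'(r)$.

Add to $\Gamma$ the orbits of the edges $\{f^jx,f^jy\}$, for all edges $\{x,y\}$ and $j\le2r'$. The result $\Gamma'$ is fine by (H1). Push $\gamma$ by iterates of $F$ into the fibre over the $r'$-th successor of $hG$. We get a closed path of length $\le r'$ in a copy of $\Gamma'$, based at $F^{r'}h$, that visits each vertex of $W$ at most once. There are only finitely many such paths. Indeed, vertices outside $W$ have finite valence, and if the path enters and leaves $w\in W$ by different edges, then these lie on a common circuit of length $\le r'$. As $F$ is injective on $M$, the vertices of $\gamma$ in $M$ range over a finite set.
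\end{proof}

\section{Graph-like subgroups}\label{s:graphlike}

In this section $Q$ denotes a subgroup of $M$ not contained in $N$. We call $Q$ \emph{basic} if
\begin{enumerate}
\item[(B1)] $Q\cap N$ is a hyperbolic group, possibly finite, and is centralized by an element of $Q\smallsetminus N$; or
\item[(B2)] $Q$ is a mapping torus subgroup over a two-ended group.
\end{enumerate}

\begin{definition}\label{built}
Let $\mathcal A$ be a conjugation invariant set of subgroups of $M$. The subgroups \emph{built from $\mathcal A$} form the smallest set that contains $\mathcal A$, all basic subgroups, and every $Q$ satisfying one of the following.
\begin{enumerate}
\item[(R)] $Q$ is hyperbolic relative to a (possibly empty) family of members of the set.
\item[(S)] $Q$ acts cofinitely on a tree, the vertex stabilizers are members of the set, and the edge stabilizers are finitely generated, virtually abelian and not contained in $N$.
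\end{enumerate}
A subgroup is \emph{graph-like} if it is obtained from basic subgroups using (S) alone.
\end{definition}

Call a group \emph{tight} if it belongs to each of its malnormal systems that carries all of its BS-subgroups. If $K=Q\cap N$ is finitely generated, call $z\in Q\smallsetminus N$ \emph{slow} if, for each $x\in K$, the word length of $z^nxz^{-n}$ in $K$ is bounded by a polynomial in $|n|$.

\begin{lemma}\label{graphlike}
Let $Q$ be graph-like, and put $K=Q\cap N$.
\begin{enumerate}
\item[(a)] $Q$ is two-ended or tight.
\item[(b)] $Q$ is a mapping torus subgroup over a finitely generated group.
\item[(c)] If $Q$ contains no $\BS(1,d)$ with $d\ge2$, then $K$ is finitely generated and every element of $Q\smallsetminus N$ is slow.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two observations. First, a member $R$ of a malnormal system contains every element that commensurates an infinite subgroup of $R$. Second, if $z$ is slow and $y\in K$, then
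$$(yz)^nz^{-n}=y\cdot zyz^{-1}\cdots z^{n-1}yz^{1-n}$$
has polynomial length, and similarly for $n<0$. So $yz$ is slow. Powers and roots of slow elements are slow too. Hence if one element of $Q\smallsetminus N$ is slow, all are.

In case (B1), let $z\in Q\smallsetminus N$ centralize $K$. Claims (b) and (c) are clear. If $K$ is finite, $Q$ is two-ended. Otherwise $z$ lies in a $\Z^2$. A member $R$ that contains this $\Z^2$ contains the finite index subgroup $K\langle z\rangle$, so $R=Q$.

In case (B2), write $Q=\langle E,s\rangle$. The end-preserving subgroup $E^+\le E$ has a finite normal subgroup $C$ with $E^+/C\cong\Z$, and $s$ acts on this quotient as multiplication by some $d\ne0$. If $a_0$ is central in $E^+$ and of infinite order, then $a=a_0^{|C|}$ satisfies $sas^{-1}=a^d$. So $\langle a,s^2\rangle\cong\BS(1,d^2)$. As $Q$ commensurates $\langle a\rangle$, it is tight. If $d=\pm1$, then $s$ normalizes $E$, and $Q$ is of type (B1) because $\mathrm{Out}(E)$ is finite.

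Now let $Q$ act on a tree as in (S), and assume the lemma for the vertex stabilizers $Q_v$. Choose $p>0$ that lies in $\chi(Q_e)$ for all edges $e$. Note that $K$ acts cofinitely on the tree.

(a) Take a malnormal system in $Q$ that carries the BS-subgroups. Suppose a member $R$ contains some $Q_v$. Then it contains each adjacent vertex stabilizer: a tight one lies in a member that shares an edge group with $R$, and a two-ended one commensurates that edge group. So $R$ contains all vertex stabilizers, and $R=Q$ by malnormality. Such an $R$ exists if some $Q_v$ is tight. Otherwise the $Q_v$ are two-ended and commensurable. Unless $Q$ is two-ended, some $h\in Q$ then acts hyperbolically. For $z\in Q_v\smallsetminus N$ we have $hz^ih^{-1}=z^j$ with $i\neq0$, and applying $\chi$ gives $i=j$. The member that contains $\langle h,z^i\rangle\cong\Z^2$ contains $Q_v$.

(b) This is a special case of \cite{CL}; here is a direct argument. Let $s\in Q$ have least positive $\chi$-value, and put $z=s^p$. The group $K$ is generated by a finite set $\Phi$ and finitely many groups $K_v=Q_v\cap N$. For these $v$ choose $z_v\in Q_v$ with $\chi(z_v)=p$. Enlarge $\Phi$ so that it contains all $zz_v^{-1}$ and $Q=\langle\Phi,s\rangle$. Write $Q_v=\langle H_v,s_v\rangle$ as in (b). Replacing $H_v$ by $s_v^{-k}H_vs_v^k$ for large $k$, we arrange that $z_vH_vz_v^{-1}\le H_v$, and that the group $H$ generated by $\Phi$ and the $H_v$ contains $z\Phi z^{-1}$. Then $zHz^{-1}\le H$. So $Q$ is a mapping torus subgroup over $\langle s^iHs^{-i}:0\le i<p\rangle$.

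(c) The $K_v$ are finitely generated, hence so is $K$. Call $z,z'\in Q\cap\chi^{-1}(p)$ equivalent if $z^nz'^{-n}$ has polynomial length in $K$. Two such elements that fix a common vertex are equivalent, by the second observation. Each edge is fixed by such an element, so all elliptic ones are equivalent. Taking $z$ elliptic and $z'=xzx^{-1}$ with $x\in K$ shows that $z$ is slow.
\end{proof}

\begin{proposition}\label{assemble}
If $Q$ is finitely generated and built from the empty set, then $Q$ is hyperbolic relative to a family of graph-like subgroups.
\end{proposition}

\begin{proof}
We induct on the construction. A basic group is hyperbolic relative to itself, and step (R) is covered by (H3). For (S) we use the gluing of Dahmani \cite{Da} and Bigdely--Wise \cite{BW}.

The vertex groups $Q_v$ are finitely generated, since $Q$ and the edge groups are. So they have Bowditch graphs $\Gamma_v$ with graph-like peripheral subgroups, which we choose equivariantly. By (H3), after adding two-ended peripheral subgroups, each incident edge group fixes a vertex of $\Gamma_v$, necessarily unique. The added groups contain edge groups, so they are basic. For each edge $[v,w]$ of the tree, identify the vertices of $\Gamma_v$ and $\Gamma_w$ fixed by its stabilizer. Every circuit of the resulting graph lies in one $\Gamma_v$, so we get a Bowditch graph for $Q$. If a vertex $x$ has infinite stabilizer, then this group acts cofinitely on the subtree $\{v:x\in\Gamma_v\}$. The edge stabilizers are groups $Q_e$ and the vertex stabilizers are peripheral in the $Q_v$, so it is graph-like.
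\end{proof}

\section{Models and their representatives}\label{s:models}

Fix $m\ge1$. An \emph{$m$-tree} for a group $G$ is a simplicial tree $T$ with a cofinite action without inversions, in which all edge stabilizers have order $m$. A vertex is \emph{big} if $|G_v|>m$, and \emph{small} otherwise. A subgroup of order $>m$ fixes at most one point. The stabilizer of a small vertex fixes all incident edges, so a small vertex has the same valence in $T$ as in $T/G$. The \emph{complexity} of $T$ is
$$\cx(T)=2b_1(T/G)+\#\{\text{orbits of big vertices}\}.$$

\begin{definition}
A \emph{model} $(G,T,\phi)$ consists of an $m$-tree and an endomorphism of $G$ that maps each vertex stabilizer injectively into a vertex stabilizer. We assume neither that $G$ is finitely generated nor that $\phi$ is injective. A \emph{representative} is a $\phi$-equivariant map $f:T\to T$ that sends vertices to vertices and edges to edge paths, possibly trivial or unreduced.
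\end{definition}

Representatives exist, and all of them induce the same self-map of the set $V$ of big vertices. The stabilizers in $M$ of the points of $V_\infty$ are the \emph{vertex tori} of the model. Two models are \emph{equivalent} if their mapping tori are isomorphic by a map respecting $\chi$ and the vertex tori. Our goal up to the end of \S\ref{s:inp} is:

\begin{theorem}\label{relative}
The mapping torus of any model is built from its vertex tori.
\end{theorem}

If $f$ maps a germ of an edge $\delta$ to a germ $\delta'$, then $\phi(G_\delta)=G_{\delta'}$, as both groups have order $m$. Since $\phi$ is injective on point stabilizers, we get:
\begin{equation}\label{germs}
\text{distinct germs at a point with the same image germ lie in distinct orbits.}
\end{equation}

We will also use the following principle. Let $(G_1,T_1,\phi_1)$ be a model obtained from a model $(G,T,\phi)$ by restriction to a subgroup and a subtree. Suppose each element of $G$ has an iterate in $G_1$, and each big vertex of $T$ has an iterate that is big in $T_1$. Then the direct limits agree, so the two models are equivalent.

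\begin{lemma}\label{saturate}
Every model is equivalent to one of the same complexity that is \emph{saturated}, meaning that $\phi(G_v)=G_{fv}$ for every big vertex $v$.
\end{lemma}

\begin{proof}
For $v$ big let $N_v=\bigcup_kt^{-k}\pi(G_{f^kv})t^k$, the stabilizer of $v_\infty$ in $N$. Then $\pi$ embeds $G_v$ in $N_v$, and $tN_vt^{-1}=N_{fv}$. In the graph of groups $T/G$, enlarge each big vertex group $G_v$ to $N_v$. This gives a group $G'\ge G$ with an $m$-tree $T'\supset T$ of the same complexity. The map $\pi$ extends to $G'$ and maps $G'_v$ isomorphically onto $N_v$, for each big $v\in T$. Conjugation by $t$ thus defines isomorphisms $G'_v\to G'_{fv}$, and these extend $\phi$ to an endomorphism of $G'$. Each element of $G'_v$, and hence of $G'$, has an iterate in $G$. So each big vertex of $T'$ has a big iterate in $T$, and the principle above applies.
\end{proof}

\begin{lemma}\label{fold}
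For any representative $f$, the model $(\phi(G),f(T),\phi)$ is equivalent to $(G,T,\phi)$, and $\cx(f(T))\le\cx(T)$. If equality holds, then $\phi$ is injective and $f$ is a quasi-isometric embedding.
\end{lemma}

\begin{proof}
Each edge of $f(T)$ is fixed by some $\phi(G_e)$, so $f(T)$ is an $m$-tree for $\phi(G)$, and the principle gives the equivalence. For the rest we use Stallings folds \cite{St}. Subdivide the source so that $f$ is simplicial. More generally, consider a simplicial surjection $h:T'\to f(T)$ from an $m$-tree of a group $G'$, equivariant for an epimorphism $G'\to\phi(G)$ that is injective on vertex stabilizers. We induct on the number of edges of $T'/G'$. If $h$ is injective, both maps are isomorphisms.

Otherwise $h$ collapses an edge $[u,u']$, or identifies two edges $[v,u]$ and $[v,u']$. In the second case the two edges have the same stabilizer. They lie in different orbits, by the argument for \eqref{germs} and the absence of inversions. Collapse or fold equivariantly. Then divide the group and the tree by the normal closure of the kernel of the map from the new vertex stabilizer to $\phi(G)$. This subgroup is generated by elliptic elements, so the quotient is a tree. We get a map of the same kind as $h$, with one edge orbit fewer.

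If $u,u'$ lie in one orbit, then $b_1$ drops by one and at most one big orbit is created. If they lie in different orbits and both are big, then one big orbit is lost. In both cases $\cx$ drops. In the remaining case $u'$, say, is small, so $G'_{u'}\le G'_u$. The new vertex stabilizer is then $G'_u$, nothing is divided out, and $\cx$ is unchanged. The quotient map has fibres of diameter at most $4$, so it is a quasi-isometry.
\end{proof}

\begin{convention}\label{conv}
Suppose that Theorem \ref{relative} fails. Until the end of \S\ref{s:inp}, let $(G,T,\phi)$ be a saturated counterexample of least complexity.
\end{convention}

By Lemma \ref{fold}, $\phi$ is injective and all representatives are quasi-isometric embeddings. In particular,
\begin{equation}\label{elliptic}
\text{a subgroup $H\le G$ is elliptic if and only if $\phi(H)$ is.}
\end{equation}
The group $G$ is neither elliptic nor two-ended, since otherwise $M$ would be a vertex torus or basic.

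Let $\DD$ be the set of $m$-trees for $G$ with the same big vertex stabilizers as $T$. Each gives an equivalent saturated model. They all have the same complexity, because $b_1(T/G)$ is the rank of the quotient of $G$ by the subgroup generated by its elliptic elements. So we may replace $T$ by any tree in $\DD$.

Deleting orbits of leaves leads to a minimal tree in $\DD$, and then $T/G$ has no small vertex of valence one. This has two consequences for minimal $T$. First, each component $U$ of a proper $G$-invariant subgraph satisfies
\begin{equation}\label{sub}
\cx(U)<\cx(T),
\end{equation}
where $U$ is viewed as a $G_U$-tree. Second, erasing the small vertices of valence two leaves a \emph{natural} tree in $\DD$, which has at most $2\cx(T)$ edge orbits by an Euler characteristic count.

\begin{lemma}\label{irred}
Let $f$ be a representative on a minimal tree $T\in\DD$. Collapsing the components of a proper $G$-invariant and $f$-invariant subgraph gives a tree $\overline T\in\DD$.
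\end{lemma}

\begin{proof}
We may assume that the subgraph contains all vertices. If each of its components projects in $T/G$ to a tree with at most one big vertex, then $\overline T\in\DD$. Otherwise $\cx(\overline T)<\cx(T)$, so $M$ is built from the vertex tori of $(G,\overline T,\phi)$. By Lemma \ref{limit} these are conjugate to groups $\langle G_U,gt^p\rangle$, where $U$ is a component with $gf^p(U)\subset U$. Such a group is the mapping torus of a model on $U$, and by \eqref{sub} it is built from the vertex tori of that model. These are vertex tori for $T$, since an element fixing $v_\infty$ for a big $v\in U$ also fixes $U_\infty$. This contradicts Convention \ref{conv}.
\end{proof}

The \emph{transition matrix} of $f$ has as $(i,j)$-entry the number of times $f(e_j)$ crosses the orbit of $e_i$. Its spectral radius is $\lambda(f)$, and $f$ is \emph{irreducible} if the matrix is. The matrix is never zero, since $f$ has unbounded image. So collapsing a maximal subgraph as in Lemma \ref{irred} gives an irreducible representative, without increasing $\lambda$. For irreducible $f$, the Perron--Frobenius theorem gives edge lengths for which $f$ stretches every edge uniformly by $\lambda(f)$.

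The proof of the next proposition adapts the use of iterated Stallings graphs by Reynolds \cite{Re} and Mutanguha \cite{Mu}.

\begin{proposition}\label{immersion}
If $\phi$ is not onto, then some tree in $\DD$ has an injective irreducible representative.
\end{proposition}

\begin{proof}
Fix $f$ on $T$, with edges of length one. Let $S_k\subset f^k(T)$ be the minimal $\phi^k(G)$-subtree of $T$. Viewed as a $G$-tree through $\phi^k$, it lies in $\DD$ by \eqref{elliptic}. The inclusion $S_{k+1}\subset S_k$ induces a map
$$\iota_k:S_{k+1}/\phi^{k+1}(G)\to S_k/\phi^k(G).$$
This map is onto. Otherwise $\phi(G)$ would preserve a component $U$ of a proper invariant subgraph of the $G$-tree $S_k$, and $(G_U,U,\phi)$ would be an equivalent model of smaller complexity.

We claim that the number of edges of $S_k/\phi^k(G)$ tends to infinity. If not, some $\iota_k$ is an isomorphism of graphs. It matches the big vertices, since they are equally many on both sides. Each vertex of $S_{k+1}$ then has the same stabilizer in $\phi^{k+1}(G)$ as in $\phi^k(G)$. Indeed, for a small vertex both groups have order $m$, and for a big one both are the full stabilizer in $G$, by saturation. So $\iota_k$ is an isomorphism of graphs of groups. Hence $\phi^{k+1}(G)=\phi^k(G)$ and $\phi$ is onto, a contradiction.

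Give $S_k$ its natural structure, keeping the metric of $T$. For a natural vertex $v$, the point $f(v)$ lies within a distance $D$, independent of $k$, of a natural vertex of $S_k$. If $v$ is big, then $f(v)$ is itself big in $S_k$. If $v$ is a branch point, then three rays of $S_k$ diverging at $v$ map to uniform quasi-geodesics that converge to three ends of $S_{k+1}$, and $f(v)$ is close to their median.

Let $f_k(v)$ be a natural vertex of $S_k$ nearest to $f(v)$. The $\phi$-image of the stabilizer of $v$ in $\phi^k(G)$ fixes the projection of $f(v)$ to $S_k$, and so it fixes $f_k(v)$. We can therefore choose $f_k$ equivariantly, and extend it by geodesics to a representative on $S_k$. For each natural edge $e$, the arc $f_k(e)$ is uniformly Hausdorff close to $f(e)$. As $f$ is a quasi-isometric embedding, the $f_k$-images of distinct natural edges have uniformly bounded overlap.

Pass to a subsequence along which each of the boundedly many natural edge orbits is either \emph{short}, of bounded length, or \emph{long}, of length tending to infinity. Long edges exist by the claim. For large $k$ the short edges form an $f_k$-invariant subgraph, and the images of distinct edges share no long edge. Collapse a maximal proper invariant subgraph that contains the short edges. The resulting representative is irreducible, and it maps distinct edges to arcs without a common edge. So it is locally injective, hence injective.
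\end{proof}

A representative is a \emph{train track map} if all its iterates are injective on each edge. We repeat the argument of Bestvina--Handel \cite{BH} to check that it stays inside $\DD$.

\begin{proposition}\label{tt}
Some tree in $\DD$ has an irreducible train track map $f$. If $\lambda(f)=1$, then $f$ is injective.
\end{proposition}

\begin{proof}
Any representative can be made irreducible on a minimal natural tree without increasing $\lambda$. Deleting leaves and collapsing invariant subgraphs replace the matrix by a principal submatrix. Suppose the matrix $A$ is irreducible, with $Aw=\lambda w$ and $w>0$. Let $e_1,e_2$ meet at a small vertex of valence two, with $w_1\le w_2$. Erase this vertex, and follow $f$ by the map that collapses $e_2$ and stretches $e_1$ over $e_1e_2$. The new matrix satisfies $A'w'\le\lambda w'$, where $w'$ is $w$ without the entry $w_2$. Each move lowers the number of edge orbits, so the process ends.

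Only finitely many irreducible non-negative integer matrices have bounded size and spectral radius. So some irreducible $f$ minimizes $\lambda=\lambda(f)$ among all representatives on trees of $\DD$. If $\lambda=1$, then $f$ maps edges to edges and permutes their orbits, so it is injective by \eqref{germs}.

Let $\lambda>1$, and let $f$ stretch uniformly. The iterated images of any arc cover $T/G$, and the points eventually mapped to vertices are dense. Suppose that $f^k$ identifies the two germs at a point $x$ with stabilizer of order $m$ and exactly two germs, with $k$ minimal. Then $f$ identifies the image germs at $y=f^{k-1}(x)$. If $k>1$, then $y\notin Gx$.

Choose short arcs $I,I'$ along these germs, with $f(I)=f(I')$, which avoid $Gx$ except possibly at $y$, and whose endpoints are eventually mapped to vertices. Subdivide at the forward orbits of these endpoints, and fold $I$ with $I'$ equivariantly. By \eqref{germs} the new tree lies in $\DD$. The induced representative still stretches by $\lambda$, and it is irreducible because the iterated images of any arc still cover the quotient. If $k>1$, the image of $x$ is a point as before, with $k$ smaller. So $x$ eventually becomes a leaf. Deleting its orbit gives a proper principal submatrix of an irreducible matrix, and lowers $\lambda$. This contradiction shows that $f$ is a train track map.
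\end{proof}

\section{Injective representatives}\label{s:inj}

\begin{proposition}\label{injcase}
If some $T\in\DD$ has an injective irreducible representative $f$, then $M$ is built from its vertex tori.
\end{proposition}

\begin{proof}
Put $\lambda=\lambda(f)$. The group $M$ acts on the direct limit $Y=\bigcup_kt^{-k}T$, with $t=f$ on $T$. If $\lambda=1$, then $Y$ is a simplicial tree, which we subdivide to avoid inversions. By Lemma \ref{limit} its edge stabilizers are mapping torus subgroups over finite groups, and its vertex stabilizers are of this kind or are vertex tori. So (S) applies.

Let $\lambda>1$, with Perron--Frobenius edge lengths in $[\epsilon,1]$. Then $Y$ is an $\mathbb R$-tree, on which $M$ acts by homotheties and $N$ by isometries. All non-degenerate subarcs of an edge of $t^{-k}T$ have the same pointwise stabilizer in $N$, of order $m$. This holds because every $t^{-j}T$ is an $m$-tree for $t^{-j}Gt^j$.

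Suppose the axes of $a,b\in N$ share an arc $J$ in such an edge, longer than twice the sum of their translation lengths. Then $a$ and $b$ normalize the finite pointwise stabilizer of $J$, and $[a,b]$ lies in it. So $b$ commutes with a power of $a$, and the two axes coincide. Call a line of $Y$ \emph{dense} if it is the axis of elements of $N$ with arbitrarily small translation length. We have shown that distinct dense lines share no arc.

\smallskip\noindent
\emph{Case 1: there is a dense line.} Being an axis, it lies in some $t^{-k}T$, so $T$ contains a dense line. The dense lines in $T$ form a $G$-invariant and $f$-invariant family. By irreducibility they partition the edges of $T$. So the incidence graph $\Sigma$ between these lines and the vertices of $T$ is a tree (the skeleton in the sense of Guirardel \cite{Gu}). The action of $G$ on $\Sigma$ is cofinite, with finite edge stabilizers, and the stabilizers of the lines are two-ended. The map $f$ embeds $\Sigma$ in itself, so $M$ acts on the direct limit tree. By Lemma \ref{limit} this action is as in (S), and its vertex stabilizers are basic or are vertex tori.

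\smallskip\noindent
\emph{Case 2: there is no dense line.} We apply Theorem \ref{comb} to $\Gamma=T$; its conclusion is a step (R) whose peripheral subgroups are vertex tori. Conditions (a) and (c) hold because $f$ multiplies distances by $\lambda$. Condition (b) corresponds to the pullback arguments of \cite{Ka,Mu}, and we prove it as follows.

For edges $e,e'$ of $T$, only finitely many $h\in N$ satisfy $|e\cap he'|\ge\epsilon/2$. Otherwise there are distinct $h_i$ that map a fixed arc of $e'$ into $e$, with the same orientation, by maps that converge. At most $m$ of them induce the same map. So suitable elements $h_ih_j^{-1}$ translate a fixed arc of $e$ by arbitrarily small non-zero amounts. Their axes contain this arc, hence coincide, and give a dense line.

Let $\Phi$ be the finite set of all such $h$, as $e,e'$ range over orbit representatives. Choose $k$ with $\Phi\subset t^{1-k}Gt^{k-1}$. Suppose that $g\in G$ and that $f^kT\cap gf^kT$ has diameter at least $3\lambda^k$. Put $h=t^{-k}gt^k$. Then $T\cap hT$ contains an edge of $T$, which overlaps some edge of $hT$ in length at least $\epsilon/2$. So $h\in G\Phi G\subset t^{1-k}Gt^{k-1}$, that is, $g\in\phi(G)$. For subtrees of a tree, a bound on the intersection bounds the intersection of the $\rho$-neighborhoods. This proves (b).
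\end{proof}

\section{INP's and pseudo-legal paths}\label{s:inp}

By Propositions \ref{immersion}, \ref{tt} and \ref{injcase}, we may now assume that $\phi$ is an automorphism and that $f$ is a train track map stretching edges by $\lambda>1$. We count illegal turns, as in \cite{Br,GL,DL}. Since $T$ need not be locally finite, nor $G$ finitely generated, we give full proofs.

A pair of distinct germs at a point is an \emph{illegal turn} if some iterate of $f$ identifies them. The resulting equivalence classes of germs, the \emph{gates}, are finite by \eqref{germs}. For a geodesic $\sigma$, let $i(\sigma)$ be the number of its illegal turns; it is \emph{legal} if $i(\sigma)=0$. We write $[\sigma]$ for the geodesic with the same endpoints as a path $\sigma$. A concatenation of $q$ geodesics reduces to a concatenation of at most $q$ subarcs of them, so $i([f\sigma])\le i(\sigma)$.

As $f$ is a quasi-isometric embedding, $f[x,z]$ lies in a uniform neighborhood of $[fx,fz]$. Summing a geometric series gives $C\ge1$ with
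\begin{equation}\label{bcc}
d(f^ny,[f^nx,f^nz])\le C\lambda^n\qquad\text{for } y\in[x,z].
\end{equation}
The decreasing limit $d_\infty(x,y)=\lim\lambda^{-n}d(f^nx,f^ny)$ is a pseudo-metric, and $f$ multiplies it by $\lambda$. By \eqref{bcc},
\begin{equation}\label{bbt}
d_\infty(x,z)\ge d_\infty(x,y)+d_\infty(y,z)-2C\qquad\text{for } y\in[x,z].
\end{equation}

A \emph{wedge} is a geodesic $\bar\alpha\beta$, where $\alpha,\beta:[0,c]\to T$ are legal arcs with a common origin and $c>0$, such that for every $s<c$ some iterate of $f$ identifies $\alpha(s)$ and $\beta(s)$. By \eqref{bcc}, $c\le C$. It is a \emph{V-path} if its endpoints are never identified. A V-path lies in no larger wedge, and its reduced image is a V-path. Each illegal turn of a reduced edge path $\sigma$ lies in a unique maximal wedge inside $\sigma$; we call these the \emph{wedges of $\sigma$}.

\begin{lemma}\label{wedges}
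Up to the action of $G$ there are only finitely many V-paths, and only finitely many wedges of reduced edge paths.
\end{lemma}

\begin{proof}
Each is the maximal wedge in its carrier, the smallest edge path containing it. So it suffices to count carriers. There are finitely many orbits of illegal turns. Starting from one, let $s$ increase. There are boundedly many $s\in(0,c)$ for which $\alpha(s)$ or $\beta(s)$ is a vertex. These two points are distinct and have a common iterated image, so by \eqref{elliptic} they are not both big. Hence at one of them there are finitely many choices for the next germ. This choice determines the gate of the next germ at the other.
\end{proof}

The endpoints of V-paths form a cofinite $f$-invariant set. We subdivide $T$ there, so that V-paths are edge paths; Lemma \ref{wedges} applies to the subdivided tree as well. We may assume that the edge lengths lie in $[\epsilon,1]$. An \emph{INP} is a V-path that is periodic under $\eta\mapsto[f\eta]$. Every V-path becomes an INP after boundedly many iterations.

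Borrowing a term from \cite{GL}, we call a reduced edge path \emph{pseudo-legal} if its wedges are INP's with disjoint interiors. It is then a concatenation of edges and INP's with legal turns at the junctions. Its reduced image is again pseudo-legal, with the same number of illegal turns. The $d_\infty$-distance of its endpoints is the total length of the edges outside the INP's.

\begin{lemma}\label{drop}
There is $n_1$ such that, for every reduced edge path $\sigma$, the path $[f^{n_1}\sigma]$ is pseudo-legal or has fewer illegal turns than $\sigma$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_0\cdots\sigma_q$ with maximal legal pieces. Let $\lambda^nc_j(n)$ be the length of the common initial segment of $f^n\bar\sigma_{j-1}$ and $f^n\sigma_j$, and put $c_0(n)=c_{q+1}(n)=0$. Then $c_j(n)$ increases to the half-length $c_j$ of the $j$-th wedge. Suppose $i([f^n\sigma])=q$. Then no piece is cancelled completely, that is, $c_j(n)+c_{j+1}(n)<|\sigma_j|$ for all $j$, and all $q$ junctions remain illegal.

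By Lemma \ref{wedges}, if $n$ exceeds a uniform bound and the $j$-th wedge is not a V-path, then $f^n$ identifies its endpoints. By maximality of the wedge the $j$-th junction is then legal, which is excluded. So all wedges are V-paths, and $c_j-c_j(n)\le C\lambda^{-n}$. If two of them overlap, they share an edge, so $c_j+c_{j+1}\ge|\sigma_j|+\epsilon$. This is excluded once $2C\lambda^{-n}\le\epsilon$. Thus the wedges are V-paths with disjoint interiors, and $[f^n\sigma]$ is pseudo-legal for $n$ uniformly large.
\end{proof}

By \eqref{elliptic}, $f$ is injective on big vertices. As $\phi$ is onto, $f$ permutes their orbits, so they are periodic. Every periodic vertex satisfies $\phi(G_v)=G_{fv}$, by saturation or by comparing orders. So $f$ permutes the periodic vertices, and it permutes the INP's, whose endpoints are periodic. A \emph{class} is a maximal set of periodic vertices at mutual $d_\infty$-distance zero. Its \emph{hull} is the subtree it spans. The map $f$ permutes the classes.

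\begin{lemma}\label{classes}
The geodesic between two points of a class is a pseudo-legal concatenation of INP's. A hull meets a legal path, or the hull of another class, in a set of diameter at most $4C$.
\end{lemma}

\begin{proof}
Let $u,v$ lie in one class. For large $n$ the path $[f^nu,f^nv]$ is pseudo-legal by Lemma \ref{drop}, hence a concatenation of INP's, say $q$ of them. Pulling back by the permutations above, we see that $f^{-j}u$ and $f^{-j}v$ are joined by a chain of $q$ INP's, for every $j$. The geodesic between them has fewer than $2q$ illegal turns. Taking $j=2qn_1$ shows that $[u,v]$ is pseudo-legal. As $d_\infty(u,v)=0$, it consists of INP's.

An arc of length $>4C$ in a hull therefore has an illegal turn at distance $>C$ from its ends. The maximal wedge at this turn is an INP with endpoints in the class. So the arc is not legal, and it determines the class.
\end{proof}

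Let $\Gamma$ be the graph obtained from $T$ by identifying each class to one vertex. Let $d_\Gamma$ be its combinatorial metric, pulled back to the vertices of $T$. Then $d_\infty\le d_\Gamma$. For the endpoints of a pseudo-legal path we also have $d_\infty\ge\epsilon\, d_\Gamma$.

\begin{lemma}\label{Gamma}
$\Gamma$ is a Bowditch graph for $G$, and $f$ induces a quasi-isometry of $\Gamma$.
\end{lemma}

\begin{proof}
Classes are $C$-quasi-convex by Lemma \ref{classes}, so $\Gamma$ is hyperbolic by (H2). A circuit of length $q$ lifts to a closed path in $T$, made of $q$ edges and of geodesics in the hulls of distinct classes. Each of these geodesics is covered by the other pieces, so it has length at most $8Cq$. We obtain a circuit of bounded length in the graph formed from $T$ by adding one edge for each INP. That graph is fine by (H1), hence so is $\Gamma$.

The inverse of $f$ on the classes extends to a $\phi^{-1}$-equivariant self-map of the vertex set of $\Gamma$, since the remaining vertices have finite stabilizers. By cofiniteness both maps are Lipschitz, and their composites are at bounded distance from the identity.
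\end{proof}

\begin{lemma}\label{uniform}
For every $R$ there is $n(R)$ such that $[f^nu,f^nv]$ is pseudo-legal whenever $d_\Gamma(u,v)\le R$ and $n\ge n(R)$.
\end{lemma}

\begin{proof}
Join $u$ to $v$ by at most $R$ edges and at most $R+1$ geodesics $\nu_j$, each with endpoints in one class, these classes being distinct. Put $I=\sum i(\nu_j)$, so that $i([u,v])\le I+2R$. The path $[f^nu,f^nv]$ is the reduction of a concatenation of at most $R$ legal paths and of the paths $[f^n\nu_j]$. The latter lie in the hulls of distinct classes and have $I$ illegal turns in total. Such a turn survives the reduction if its vertex lies on no other piece. By Lemma \ref{classes}, for all $n$,
$$i([f^nu,f^nv])\ge I-2R(R+1)(4C/\epsilon+1).$$
So the number of illegal turns can drop only a number of times bounded in terms of $R$, and Lemma \ref{drop} applies.
\end{proof}

\begin{proposition}\label{autcase}
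$M$ is hyperbolic relative to stabilizers of classes.
\end{proposition}

\begin{proof}
We check the hypotheses of Theorem \ref{comb}. Condition (b) is empty. If $u,v$ lie in distinct classes and $d_\Gamma(u,v)\le R$, then their images under $f^{n(R)}$ are at $d_\infty$-distance at least $\epsilon$. After $j$ more steps their $d_\Gamma$-distance is at least $\epsilon\lambda^j$. This gives (c).

For (a), let $u,v$ be vertices and put $L_j=d_\Gamma(f^ju,f^jv)$. Fix $R$ and $n\ge n(R)$. Cut a $\Gamma$-geodesic from $u$ to $v$ into $q\le L_0/R+1$ pieces of length at most $R$. By Lemma \ref{uniform}, $[f^nu,f^nv]$ is a concatenation of at most $q$ edge subpaths of pseudo-legal paths. Each becomes pseudo-legal after removing length at most $2C$ at each end, so its endpoints satisfy $d_\infty\ge\epsilon\,d_\Gamma-8C$. Summing with \eqref{bbt} gives $d_\infty(f^nu,f^nv)\ge\epsilon L_n-10Cq$. On the other hand $L_{2n}\ge\lambda^nd_\infty(f^nu,f^nv)$. Hence
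$$\epsilon L_n\le\lambda^{-n}L_{2n}+\frac{10C}{R}L_0+10C.$$
Taking first $R$ and then $n$ large proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
By Proposition \ref{autcase}, it remains to show that the stabilizer in $M$ of a class $\omega$ is built from vertex tori. With $t$ acting as $f$, the group $M$ acts on the graph whose vertices are the periodic vertices and whose edges are the INP's. Its components are the classes.

An INP with endpoints in $\omega$ has no interior point in $\omega$, since its two halves are legal. So by Lemma \ref{classes}, two points of $\omega$ are adjacent exactly when no point of $\omega$ lies between them in $T$. The maximal cliques of $\omega$ are thus the boundaries of the components of $\mathrm{hull}(\omega)\smallsetminus\omega$. Hence the incidence graph between points and maximal cliques is a tree, and the stabilizer of $\omega$ acts on it. (If $\omega$ is a single point, take this point as the tree.)

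All INP's of a clique that start at a given point start with the same edge. An edge lies in finitely many INP's, so the cliques are finite and have finite stabilizers in $G$. An incident pair is determined by an oriented INP, so there are finitely many $G$-orbits of such pairs. By Lemma \ref{limit} the action is as in (S), and its vertex stabilizers are basic or are vertex tori. This contradicts Convention \ref{conv}.
\end{proof}

\section{Proof of the Main theorem}\label{s:proof}

\begin{proof}[Proof of Proposition \ref{access}]
We induct on the number of edges of the graph of groups; with no edges there is nothing to prove. Let $m$ be the least order of an edge group. In the Bass--Serre tree, collapse all edges whose stabilizer has order $>m$, to get an $m$-tree $T$.

Let $U$ be a collapsed subtree, possibly a single vertex. For $v\in U$ the group $\phi(G_v)$ is finite or one-ended, so it is elliptic in $T$. If $U$ has edges, then each $\phi(G_v)$ fixes a unique vertex of $T$. For adjacent $v$ it is the same vertex, as the two groups share a subgroup of order $>m$. This vertex is therefore fixed by $\phi(G_U)$. So $(G,T,\phi)$ is a model, and by Theorem \ref{relative} $M_\phi$ is built from mapping torus subgroups over conjugates of the groups $G_U$. These have decompositions with fewer edges, so the induction hypothesis applies.
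\end{proof}

For one-ended groups we follow the usual route through the JSJ decomposition, as in \cite{DK}, keeping track of torsion.

\begin{lemma}\label{oneended}
If $G$ is a one-ended hyperbolic group, then $M_\phi$ is built from the empty set.
\end{lemma}

\begin{proof}
One-ended hyperbolic groups are co-Hopfian, by Sela \cite{Se} and, with torsion, Moioli \cite{Mo}. So $\phi$ is an automorphism, and $M_\phi$ acts on Bowditch's canonical JSJ tree \cite{Bo1}. We take this tree to be a point if $G$ is virtually a closed surface group. The edge stabilizers in $G$ are two-ended, so those in $M_\phi$ are virtually $\Z^2$ and not contained in $N$. By (S) it suffices to treat a vertex stabilizer $Q=G_v\rtimes\Z$. If $G_v$ is two-ended or rigid, then the monodromy has finite order in $\mathrm{Out}(G_v)$ (see \cite{Le,GuL}), so $Q$ is basic.

Otherwise $G_v$ has a characteristic finite index subgroup $\pi_1S$, with $S$ a compact orientable hyperbolic surface. Conjugation by $Q$ preserves the boundary subgroups, so it induces a virtually cyclic group of mapping classes. This group preserves the canonical reduction system of the monodromy (see \cite{FM}). Hence $Q$ acts on the dual tree, again with virtually $\Z^2$ edge stabilizers not contained in $N$. Each vertex stabilizer $Q_w$ contains with finite index the mapping torus of the identity, or of a pseudo-Anosov map, of a subsurface.

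In the first case some $z\in Q_w\smallsetminus N$ centralizes a finite index normal subgroup of the non-elementary hyperbolic group $Q_w\cap N$. That subgroup has finite centralizer in $Q_w\cap N$, so a power of $z$ centralizes $Q_w\cap N$, and $Q_w$ is basic. In the second case, Thurston's hyperbolization \cite{Th} and Mostow--Prasad rigidity show that $Q_w$ maps with finite kernel onto a lattice in $\mathrm{Isom}(\mathbb H^3)$. So it is hyperbolic relative to its cusp groups, which are basic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{hyp}]
By Dunwoody \cite{Du}, $G$ splits as in Proposition \ref{access}. The vertex groups are quasi-convex, hence hyperbolic. So $M_\phi$ is built from the empty set, by Lemma \ref{oneended}. By Proposition \ref{assemble} and (H3), it is hyperbolic relative to graph-like subgroups $P_1,\dots,P_r$, none of them two-ended. They are tight by Lemma \ref{graphlike}(a).

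By (H3), the conjugates of the $P_i$ form a malnormal system that carries all BS-subgroups. Given another such system, its infinite intersections with $P_i$ form a malnormal system in $P_i$ that carries the BS-subgroups of $P_i$. By tightness, the other system carries $P_i$. So the conjugates of the $P_i$ form the malnormal hull. Every relatively hyperbolic structure on $M_\phi$ or on $P_i$ gives a malnormal system that carries the BS-subgroups, so (2) follows. If there are no BS-subgroups, then the hull is empty and $M_\phi$ is hyperbolic. Hyperbolic groups have no BS-subgroups, so Corollary \ref{hyp} follows too.

By Lemma \ref{graphlike}(b), $P_i=\langle H_i,s_i\rangle$ with $H_i\le N$ finitely generated. After conjugating by a large power of $t$, we have $H_i\le G$ and $s_i\in Gt^{p_i}$. The Cayley graph of $P_i$ for $H_i\cup\{s_i\}$ is quasi-isometric to its Bass--Serre tree, so (H4) gives (1).

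Under the hypothesis of (3), the group $P_i\cap N=\bigcup_ks_i^{-k}H_is_i^k$ is finitely generated by Lemma \ref{graphlike}(c). So it equals $H_i$, and $s_i$ is slow. Finally, let $\phi$ be an automorphism, and suppose $sas^{-1}=a^d$ with $d\ge2$ and $a$ of infinite order. Then $a\in N=G$. So $s$ normalizes the maximal two-ended subgroup of $G$ that contains $a$. This is impossible, since $\langle a\rangle$ and $\langle a^d\rangle$ have different indices in it.
\end{proof}

\begin{remark}\label{compare}
Let $\phi$ be an automorphism of a torsion-free hyperbolic group. The mapping tori of the maximal polynomially growing subgroups form a relatively hyperbolic structure on $M_\phi$, and they are parabolic in every such structure \cite[\S1]{DK}. By Theorem \ref{main}(2), they are the conjugates of the $P_i$.
\end{remark}

\section{The Rapid Decay property}\label{s:rd}

A finitely generated group has \emph{Rapid Decay} if there is a polynomial $p$ such that $\|\psi*\xi\|_2\le p(n)\|\psi\|_2\|\xi\|_2$ for every $\ell^2$-function $\xi$ and every $\psi$ supported in the ball of radius $n$. Hyperbolic groups have this property \cite{dlH}. Jolissaint \cite{Jo} proved that it passes to finitely generated subgroups and fails for amenable groups of exponential growth. He also proved that it passes from $H$ to $H\rtimes_\alpha\Z$ when the lengths of the $\alpha^n$-images of the generators are bounded by a polynomial in $|n|$. Dru\c tu--Sapir \cite{DS2} proved that a relatively hyperbolic group has it if its peripheral subgroups do. We combine these results as in \cite{GL}.

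\begin{proof}[Proof of Corollary \ref{RD}]
For $d\ge2$ the group $\BS(1,d)$ is amenable of exponential growth, so it does not embed in a group with Rapid Decay. Conversely, suppose that $M_\phi$ contains no such subgroup. Each $H_i$ has Rapid Decay, being a finitely generated subgroup of $G$. By Theorem \ref{main}(3), $P_i=H_i\rtimes\langle s_i\rangle$ with $s_i$ slow, so $P_i$ has Rapid Decay. By Theorem \ref{main}(2), so does $M_\phi$.
\end{proof}

\end{document}
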